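\documentclass[11pt,twoside,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\renewcommand{\phi}{\varphi}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\ex}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Embedding of CAT(0) cube complexes\\ in a product of binary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the vertex set of every CAT(0) cube complex of bounded degree has a bilipschitz embedding into a finite product of binary trees. The number of factors depends only on the dimension. This answers a question of Davies and Petyt in a strong form. It follows that every cocompactly cubulated group embeds quasiisometrically into a finite product of free groups of rank two.
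\end{abstract}

\section{Introduction}

We study a CAT(0) cube complex $X$ of bounded degree, i.e.\ there is a number $\Delta$ such that every vertex lies on at most $\Delta$ edges. We identify $X$ with its vertex set, which carries the path metric $d$ of the 1-skeleton. Products have the $l_1$-metric, and $T$ denotes the rooted binary tree.

Chepoi and Hagen \cite{CH} found such a complex which has no isometric embedding into a finite product of trees. Davies and Petyt gave 2-dimensional examples. They asked whether there is an example which does not even embed quasiisometrically \cite[Question 2]{DP}. Their question allows trees of infinite valence. We prove that there is no example, and that binary trees suffice.

\begin{Thm}\label{main}
For every $n$ there is a number $N$ such that every CAT(0) cube complex $X$ of dimension at most $n$ and of bounded degree admits a bilipschitz embedding
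$$X\to T\times\cdots\times T\qquad(N\mbox{ factors}).$$
The bilipschitz constant depends only on $n$ and on the bound for the degree.
\end{Thm}

A count of the points in a ball shows that the bound on the degree is also necessary.

Quasiisometric embeddings into products of binary trees were known for hyperbolic groups \cite{BDS}, for right angled Artin and Coxeter groups \cite{R}, and for groups which are hyperbolic relative to virtually abelian subgroups \cite{N}. A general $X$ has finite asymptotic dimension \cite{W}, and therefore a coarse embedding into a finite product of trees (see \cite{K}). But finite asymptotic dimension does not suffice to bound the valence, even for a coarse embedding \cite{LC}.

Theorem \ref{main} needs no hypothesis on the hyperplanes or on their stabilizers. Thus we obtain:

\begin{Cor}\label{groups}
A group which acts properly and cocompactly on an $n$-dimensional CAT(0) cube complex embeds quasiisometrically into the product of $N$ free groups of rank two, and into the product of $N$ hyperbolic planes.
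\end{Cor}

Nairne \cite{N} asked whether some finitely generated group embeds quasiisometrically into a finite product of trees, but into no finite product of binary trees. By Corollary \ref{groups} such a group cannot be cocompactly cubulated. For arbitrary groups the question remains open.

Together with results of \cite{BGTT} and \cite{BST} the theorem gives:

\begin{Cor}\label{tww}
CAT(0) cube complexes of bounded degree and cocompactly cubulated groups have finite twin-width, and their separation profile is $O(r/\log r)$.
\end{Cor}

The proof has three steps. First we distribute the hyperplanes between a base vertex and a vertex $x$ over boundedly many words, each a Lipschitz function of $x$ (Proposition \ref{cover}). Then we replace the hyperplanes by letters from a finite alphabet (Proposition \ref{labels}). Lowering the valence by finite labels on words of walls is a technique of \cite{DS}; our labels come from the local lemma, used as for nonrepetitive colourings \cite{AGHR}. These labels separate two words only if the base vertex is well placed. In the last step we change the base vertex along the word, at all scales, without using more than boundedly many factors.

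\section{CAT(0) Cube Complexes}

In this section we describe a cube complex by a partially ordered set, and we study certain ideals of this set.

\subsection{Hyperplanes and Ideals}

An {\it ideal} of a poset is a subset which is closed downwards. In all our posets the ideals $\dn a=\{b\mid b\le a\}$ are finite. The {\it level} $\lev(a)$ is the largest cardinality of a chain in $\dn a$. We write $a\parallel b$ if $a$ and $b$ are incomparable, and $I-a$ for $I\setminus\{a\}$. The {\it width} of a poset is the largest cardinality of an antichain. By Dilworth's theorem a finite poset of width $w$ can be partitioned into $w$ chains.

Let $X$ have dimension at most $n$, and fix a vertex $o$. Let $P$ be the set of hyperplanes, where $a<b$ if $a$ separates $o$ from $b$. Let $P_x$ be the set of hyperplanes which separate $o$ from $x$. The following facts are standard \cite{Ro,S}.
\begin{description}
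\item[(i)] $P_x$ is a finite ideal and $d(x,y)=|P_x\triangle P_y|$.
\item[(ii)] Every ideal contained in some $P_x$ is equal to $P_z$ for a vertex $z$.
\item[(iii)] Two hyperplanes cross if and only if they are incomparable and lie in a common $P_x$. In particular $P_x$ has width at most $n$.
\end{description}
We write $z\le x$ if $P_z\subset P_x$. Let $\phi(x)$ be the vertex obtained by removing all maximal elements from $P_x$. If $P_x\setminus P_y$ is not empty, it contains one of these elements. Hence
\begin{equation}\label{flow}
d(x,\phi^R(x))\le nR,\qquad\mbox{and}\qquad \phi^R(x)\le y\ \mbox{ if }\ |P_x\setminus P_y|\le R .
\end{equation}

The finite words over a set form a tree. We denote by $|u|$ the length of a word and by $u\wedge v$ the longest common prefix of two words. Put $\ex uv=|u|-|u\wedge v|$. Then $\ex uw\le\ex uv+\ex vw$, and the metric of the tree is $d(u,v)=\ex uv+\ex vu$. A word $a_1a_2\ldots$ over a poset is {\it increasing} if $a_1<a_2<\cdots$.

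\subsection{Corners}

We use the generic nilpotent operator of a poset. By results of Saks and Gansner its Jordan type is the Greene--Kleitman partition. Lemmas \ref{column}(a) and \ref{corner}(a) belong to that theory, see \cite{BF}. We prove all that we need.

Take independent variables $\nu_{ab}$ for $b<a$ in $P$. Consider the vector space over the field $\Q(\nu_{ab})$ with basis $e_a$, $a\in P$, and the operator
$$f(e_a)=\sum_{b<a}\nu_{ab}\,e_b .$$
For a finite ideal $I$ the span $V_I$ of the $e_a$, $a\in I$, is invariant, and $f$ is nilpotent on it. For $i\ge1$ put
$$h_i(I)=\dim f^{i-1}V_I/f^iV_I .$$
If $a$ is maximal in $I$, let $\col_I(a)\ge1$ be the least $i$ with $f^ie_a\in f^iV_{I-a}$.

\begin{Lem}\label{column}
Let $a$ be maximal in the finite ideal $I$.
\begin{description}
\item[(a)] $h_i(I)\ge h_{i+1}(I)$. The difference $h_i(I)-h_i(I-a)$ is $1$ for $i=\col_I(a)$, and $0$ otherwise. In particular $h_i$ is monotone under inclusion.
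\item[(b)] If $a$ is also maximal in $I'\supset I$, then $\col_{I'}(a)\le\col_I(a)$.
\item[(c)] If $i=\col_I(a)$ and $b<a$, then $f^{i-1}e_b\in f^iV_I$.
\end{description}
\end{Lem}

\begin{proof}
(a) The operator $f$ maps each of the quotients onto the next one. The relation $f^ie_a\in f^iV_{I-a}$ persists when $i$ grows. So $\dim f^iV_I-\dim f^iV_{I-a}$ is $1$ for $i<\col_I(a)$, and $0$ otherwise.

(b) holds since $V_{I-a}\subset V_{I'-a}$.

(c) We have $\sum_{b<a}\nu_{ab}f^{i-1}e_b\in f^iV_{I-a}$. This subspace and the vectors $f^{i-1}e_b$ are defined over the field generated by the $\nu_{a'b'}$ with $a'\ne a$. The $\nu_{ab}$ are linearly independent over that field. Hence each $f^{i-1}e_b$ lies in the subspace.
\end{proof}

\begin{Def}
A corner is a nonempty finite ideal $Z$ such that $\col_Z$ has the same value on all maximal elements of $Z$. This value is the index of $Z$. The number of maximal elements is the size of $Z$.
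\end{Def}

Every ideal $\dn a$ is a corner of size one.

\begin{Lem}\label{corner}
Let $Z,Z'$ be corners of size $k$ with indices $i,i'$. Let $A$ be the set of maximal elements of $Z$ which do not lie in $Z'$.
\begin{description}
\item[(a)] $h_i(Z)=k$.
\item[(b)] If $Z\subsetneq Z'$, then $Z$ and $Z'$ have no maximal element in common.
\item[(c)] If $i\le i'$, then every $a\in A$ is a maximal element of a corner which has size greater than $k$ and is contained in $Z\cup Z'$.
\item[(d)] If $i\le i'$ and $A\ne\emptyset$, then fewer than $|A|$ maximal elements of $Z'$ lie below elements of $A$.
\end{description}
\end{Lem}

\begin{proof}
(a) By Lemma \ref{column}(c) the vectors $f^{i-1}e_a$ with $a$ maximal span $f^{i-1}V_Z/f^iV_Z$. They are independent in this quotient, because $f^{i-1}e_a$ does not lie in $f^{i-1}V_{Z-a}$, and this space contains $f^iV_Z$.

(b) Some maximal element $a'$ of $Z'$ lies outside $Z$. Thus $h_{i'}(Z)\le h_{i'}(Z'-a')=k-1<h_i(Z)$, and so $i<i'$. A common maximal element would give $i'\le i$ by Lemma \ref{column}(b).

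(c) The element $a$ is maximal in $Y=Z\cup Z'$, and $j=\col_Y(a)\le i\le i'$. Hence
$$h_j(Y)>h_j(Y-a)\ge h_j(Z')\ge h_{i'}(Z')=k .$$
Let $Y'\subset Y$ be a minimal ideal with $h_j(Y')=h_j(Y)$. It contains $a$. By Lemma \ref{column}(a) it is a corner of index $j$, and by (a) its size is $h_j(Y)>k$.

(d) Let $C$ be the set of maximal elements of $Z'$ below elements of $A$. Then $I=(Z\cap Z')\setminus C$ is an ideal. The operator $f$ acts on $U=f^{i-1}V_Z/f^{i-1}V_I$. For $c\in Z$ let $\bar c\in U$ be the class of $f^{i-1}e_c$. If $c$ is not maximal in $Z$, then $\bar c\in fU$ by Lemma \ref{column}(c).

For $c\in C$ we have $f^{i-1}e_c\notin f^{i-1}V_{Z'-c}$, since $i-1<i'$. So the classes $\bar c$, $c\in C$, are linearly independent. They lie in $fU$. They are killed by $f$, because $\dn c-c\subset I$. Hence
$$|C|\le\dim\ker(f|_{fU})=\dim fU/f^2U .$$
A maximal element of $Z$ which is not in $A$ lies in $I$. Therefore $fU/f^2U$ is spanned by the $f\bar a$ with $a\in A$. Any one of these can be omitted, since $f^ie_a\in f^iV_{Z-a}$. Thus $|C|\le|A|-1$.
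\end{proof}

\section{Words of Hyperplanes}

The degree of $X$ plays no role in this section.

\subsection{Systems and Stacks}

\begin{Def}
A system on $X$ is a poset $Q$ together with finite ideals $Q(x)$, $x\in X$, such that the width of $Q(x)$ is bounded and $|Q(x)\triangle Q(y)|$ is bounded for adjacent $x,y$. A stack is a Lipschitz map $\sigma$ which assigns to each $x$ an increasing word with letters in $Q(x)$. The system is stackable if there are finitely many stacks $\sigma_j$ such that every element of $Q(x)$ is a letter of some $\sigma_j(x)$.
\end{Def}

In each construction of this section, the number of the new stacks and their Lipschitz constants depend only on the corresponding numbers for the given stacks and on the two bounds in this definition.

\begin{Lem}\label{split}
Let $\tau$ be a Lipschitz map which assigns to $x$ a word over $Q(x)$ in which no letter is less than or equal to an earlier letter. Then finitely many stacks contain, for each $x$, all letters of $\tau(x)$.
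\end{Lem}

\begin{proof}
Suppose that a poset of width at most $w$ is presented element by element, each new element being maximal when it appears. Felsner \cite{F} gives a rule which assigns each element immediately to one of $\binom{w+1}2$ chains. Apply this rule to $\tau(x)$. The letters assigned to one chain form an increasing subword. The assignment of a letter depends only on the prefix which ends with it, so passing to the subword does not increase distances.
\end{proof}

Next we construct one word which contains every element of an ideal, except for those which can be charged to an incomparable element.

\begin{Lem}\label{canonical}
On every poset $Q$ there are a relation ``$a$ serves $c$'', which implies $a\parallel c$, and increasing words $\Phi(I)$ over the finite ideals $I$, with the following properties.
\begin{description}
\item[(a)] $d(\Phi(I),\Phi(I'))\le4\,|I\triangle I'|$.
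\item[(b)] An element serves at most two elements of any chain.
\item[(c)] If $a$ serves $c$, $a'$ serves $c'$ and $a'<a$, then $c\not\le c'$.
\item[(d)] If $c\in I$ is served by no element of $I$, then $c$ is a letter of $\Phi(I)$.
\end{description}
\end{Lem}

\begin{proof}
Let $\lambda(I)$ be the largest level in $I$, with $\lambda(\emptyset)=0$. We define $\Phi(I)$ and words $\omega(b)$ by induction. Let $\Phi(\emptyset)$ be empty, and let $\omega(b)$ be the word $\Phi(\dn b-b)$ followed by $b$. Call $u$ {\it admissible} for $I\ne\emptyset$ if
$$\ex u{\omega(b)}\le2(\lambda(I)-\lev(b))\qquad\mbox{for all }b\in I .$$
Admissible words are prefixes of $\omega(b)$ for any $b$ of level $\lambda(I)$. Let $\Phi(I)$ be the longest of them. It is increasing, so $|\Phi(I)|\le\lambda(I)$ and $|\omega(b)|\le\lev(b)$.

Let $s$ be an integer with $s\ge|u|$ and $s\ge\lev(b)-1$. If $\ex u{\omega(b')}\le2(s-\lev(b'))$ for all $b'<b$, then
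\begin{equation}\label{step}
\ex u{\omega(b)}\le2(s-\lev(b))+2 .
\end{equation}
Indeed, erase the last $2(s-\lev(b)+1)$ letters of $u$. The result is empty or admissible for $\dn b-b$, and hence a prefix of $\omega(b)$.

(a) We may assume $I=I'-b$. By (\ref{step}) with $s=\lambda(I)$, the word $\Phi(I)$ without its last two letters is admissible for $I'$. Since $\lambda(I')\le\lambda(I)+1$, the word $\Phi(I')$ without its last two letters is empty or admissible for $I$. This gives (a).

Now put
$$\epsilon(c,a)=\ex{\omega(c)}{\omega(a)}-2(\lev(c)-\lev(a)).$$
This function satisfies the triangle inequality. For $a<c$ the definition of $\omega(c)$ gives $\epsilon(c,a)\le-1$. Thus $\epsilon(c',a)\le\epsilon(c,a)-1$ whenever $c<c'$. We say that $a$ serves $c$ if
$$a\parallel c,\qquad\epsilon(c,a)>0,\qquad\epsilon(c,a')\le0\ \mbox{ for all }a'<a .$$
The last condition implies $\lev(a')\le\lev(c)$ for all $a'<a$. So (\ref{step}) applies to $u=\omega(c)$ and $s=\lev(c)$, and $\epsilon(c,a)\in\{1,2\}$. This proves (b). In (c), the inequality $c\le c'$ would give $\epsilon(c',a')\le\epsilon(c,a')\le0$.

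(d) We have $\epsilon(c,a)\le0$ for all $a\in I$ with $a\not>c$, because a minimal counterexample would serve $c$. We show by induction that $\omega(c)$ is admissible for every ideal $I'\subset I$ containing $c$. If $b\in I'$ and $b>c$, then $\omega(c)$ is admissible for $\dn b-b$, so $\ex{\omega(c)}{\omega(b)}=0$. For the other $b\in I'$ the required inequality follows from $\epsilon(c,b)\le0$. Hence $\omega(c)$ is a prefix of $\Phi(I)$.
\end{proof}

\begin{Lem}\label{pairs}
Suppose that a system $Q$ has finitely many stacks $\tau_j$ such that, of any two incomparable elements of $Q(x)$, at least one is a letter of some $\tau_j(x)$. Then $Q$ is stackable.
\end{Lem}

\begin{proof}
We use induction on the bound $w$ for the width, the case $w=0$ being trivial. Let $\sigma$ be one of the $\tau_j$. Consider the pairs $(u,c)$, where $u$ is an increasing word whose last letter $\hat u$ serves $c$. Define a partial order by
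$$(u,c)\le(u',c')\iff u\mbox{ is a prefix of }u'\mbox{, and }c\le c'\mbox{ or }c<\hat u' .$$
Let $Q^\sigma(x)$ consist of the pairs for which $u$ is a prefix of $\sigma(x)$ and $c\in Q(x)$. This is a finite ideal. For two of its elements Lemma \ref{canonical}(c) gives
\begin{equation}\label{consistent}
c\le c'\ \Longrightarrow\ (u,c)\le(u',c') .
\end{equation}
In particular $c$ determines $u$. By Lemma \ref{canonical}(b) each $u$ occurs in at most $2w$ elements of $Q^\sigma(x)$. Hence $|Q^\sigma(x)\triangle Q^\sigma(y)|$ is bounded for adjacent $x,y$.

Let $(u_1,c_1),\ldots,(u_l,c_l)$ be an antichain in $Q^\sigma(x)$, where $u_l$ is the longest of the words. The $c_i$ form an antichain by (\ref{consistent}). No $c_i$ is less than $\hat u_l$, by the definition of the order. Also $c_i\not\ge\hat u_l$, since $c_i\parallel\hat u_i\le\hat u_l$. Thus $c_1,\ldots,c_l,\hat u_l$ is an antichain in $Q(x)$. So $Q^\sigma$ is a system of width at most $w-1$.

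For each $j$, the elements $(u,c)\in Q^\sigma(x)$ with $c$ in $\tau_j(x)$ form an increasing word, by (\ref{consistent}). Let $x,y$ be adjacent. The pairs for which $u$ is a prefix of $\sigma(x)\wedge\sigma(y)$ and $c$ is a letter of $\tau_j(x)\wedge\tau_j(y)$ form a common prefix of the words for $x$ and $y$. There are only boundedly many other letters. So these words are stacks for $Q^\sigma$. Incomparable pairs have incomparable second entries, hence these stacks satisfy the hypothesis of the lemma. By induction $Q^\sigma$ is stackable.

Replace each letter $(u,c)$ in a stack for $Q^\sigma$ by $c$. By (\ref{consistent}), Lemma \ref{split} applies to the result. We obtain finitely many stacks for $Q$ which contain every $c\in Q(x)$ served by a letter of some $\tau_j(x)$. Add the $\tau_j$ and the stack $x\mapsto\Phi(Q(x))$. If $c\in Q(x)$ is not a letter of $\Phi(Q(x))$, it is served by some $a\in Q(x)$. Then $a\parallel c$, so $a$ or $c$ is a letter of some $\tau_j(x)$. In both cases $c$ lies in one of our stacks.
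\end{proof}

\subsection{The System of Hyperplanes}

\begin{Pro}\label{cover}
There are integers $m$ and $L$, depending only on $n$, and $L$-Lipschitz maps $\sigma_1,\ldots,\sigma_m$ from $X$ to increasing words over $P$, such that $P_x$ is the set of all letters of $\sigma_1(x),\ldots,\sigma_m(x)$.
\end{Pro}

\begin{proof}
Let $Q_k(x)$ be the set of corners of size $k$ contained in $P_x$, ordered by inclusion. Partition $P_x$ into $n$ chains. Let $Z,Z'\in Q_k(x)$ have their maximal elements in the same $k$ chains, and let the index of $Z$ be at most that of $Z'$. A maximal element of $Z$ outside $Z'$ lies above the maximal element of $Z'$ in its chain. By Lemma \ref{corner}(d) there is no such element, so $Z\subset Z'$. Thus $Q_k(x)$ is a union of $\binom nk$ chains. By Lemma \ref{corner}(b) a hyperplane is maximal in at most $\binom nk$ members of $Q_k(x)$. If $P_y=P_x-a$, then $a$ is maximal in every member of $Q_k(x)\setminus Q_k(y)$. Hence $Q_k$ is a system.

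We prove by descending induction on $k$ that finitely many stacks for the system $P_x$ contain the maximal elements of all corners in $P_x$ of size at least $k$. For $k>n$ there is nothing to prove, and $k=1$ is the proposition. So let $\tau_1,\ldots,\tau_l$ be such stacks for $k+1$. It suffices to show that $Q_k$ is stackable. Indeed, in a stack for $Q_k$ replace each corner by its maximal elements, in a fixed order. By Lemma \ref{corner}(b) we can then apply Lemma \ref{split}.

For $S\subset\{1,\ldots,l\}$ let $R_S$ be the set of tuples $(Z,(u_j)_{j\in S})$, where $Z$ is a corner of size $k$ and the $u_j$ are increasing words whose last letters $\hat u_j$ are distinct maximal elements of $Z$. We order the tuples by inclusion in the first entry and by the prefix relation in the others. Let $R_S(x)$ be the ideal of those tuples for which $Z\subset P_x$ and each $u_j$ is a prefix of $\tau_j(x)$.

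If two tuples in $R_S(x)$ satisfy $Z\subset Z'$, then $\hat u_j\le\hat u_j'$, since $\hat u'_j$ is maximal in $Z'$. So the first entry identifies $R_S(x)$ with a subposet of $Q_k(x)$. If $y$ is adjacent to $x$, a tuple in $R_S(x)\setminus R_S(y)$ has $Z\notin Q_k(y)$, or some $\hat u_j$ lies beyond $\tau_j(x)\wedge\tau_j(y)$. There are boundedly many such tuples. Thus $R_S$ is a system, and $R_\emptyset=Q_k$.

We show by descending induction on $|S|$ that $R_S$ is stackable. Take two incomparable tuples in $R_S(x)$, with corners $Z,Z'$, the index of $Z$ being at most that of $Z'$. The set $A$ of Lemma \ref{corner} is not empty. If $\hat u_j\in A$, then $\hat u'_j<\hat u_j$. So by Lemma \ref{corner}(d) some $a\in A$ differs from all $\hat u_j$. By Lemma \ref{corner}(c), $a$ is a letter of some $\tau_g(x)$. A chain contains at most one maximal element of $Z$, hence $g\notin S$. Therefore the first tuple is obtained from a tuple in $R_{S\cup\{g\}}(x)$ by forgetting $u_g$.

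The systems $R_{S\cup\{g\}}$, $g\notin S$, are stackable by induction, and forgetting $u_g$ turns their stacks into stacks for $R_S$. We have just shown that these satisfy the hypothesis of Lemma \ref{pairs}. (For $|S|=l$ the argument shows that there are no incomparable tuples.) Hence $R_S$ is stackable.
\end{proof}

\begin{Rem}
An element of $P_x\setminus P_y$ is a letter of some $\sigma_j(x)$ beyond $\sigma_j(x)\wedge\sigma_j(y)$. Hence
\begin{equation}\label{lower}
d(x,y)\le\sum_j d(\sigma_j(x),\sigma_j(y)).
\end{equation}
So the $\sigma_j$ embed $X$ into a product of trees. In general these trees have infinite valence, also if $X$ has bounded degree.
\end{Rem}

\section{Trees of Bounded Valence}

From now on $X$ has degree at most $\Delta$, and $\sigma_1,\ldots,\sigma_m$ and $L$ are as in Proposition \ref{cover}. We fix
$$K=820\,m(m+1),\qquad H=LK+3,$$
and the least integer $k_0$ with $2^{k_0}>3H$. These numbers depend only on $n$.

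\subsection{Finite Labels}

\begin{Pro}\label{labels}
There are a finite set $\Omega$ and a number $r_0$, depending only on $n$ and $\Delta$, and for each $z\in X$ a map $\xi_z$ from increasing words over $P$ to $\Omega$, with the following property.

Let $r\ge r_0$ be a power of $2$ and let $s$ be a positive multiple of $r$. Let $x,y\ge z$ satisfy $d(x,y)\le Kr$. Let $a_1\ldots a_{s+r}$ and $a'_1\ldots a'_{s+r}$ be increasing words over $P_x$ and $P_y$, and put $Z_i=P_z\cup\dn a_i$, $Z'_i=P_z\cup\dn a'_i$. If
$$a_{s-r+1}\notin P_y,\qquad|Z_s\setminus Z_{s-r+1}|\le r^6,\qquad|Z_s\triangle Z'_s|\le r^6,$$
then $\xi_z(a_1\ldots a_i)\ne\xi_z(a'_1\ldots a'_i)$ for some $i$ with $s-r<i\le s+r$.
\end{Pro}

The proof uses a colouring with polynomially many colours.

\begin{Lem}\label{poly}
There is $C=C(n,\Delta)$ such that for every integer $R\ge2$ the vertices of $X$ can be coloured with $R^C$ colours in the following way: distinct vertices which have distance at most $R$ and a common upper bound have different colours.
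\end{Lem}

\begin{proof}
Let $g(n,l)$ be the least number of colours which suffices, in every based complex of dimension at most $n$ and degree at most $\Delta$, to colour the hyperplanes of level at most $l$ so that crossing hyperplanes have different colours. We have $g(0,l)=g(n,0)=0$, and we claim
$$g(n,l)\le g(n,l-1)+\Delta\,(1+g(n-1,l)).$$
There are at most $\Delta$ minimal hyperplanes $a$, and each gets its own colour. Such an $a$ is a CAT(0) cube complex of smaller dimension and degree at most $\Delta$, based at the midpoint of an edge at $o$. Its hyperplanes correspond to the hyperplanes crossing $a$, with the same crossings and no larger levels. So these need $g(n-1,l)$ further colours.

For a remaining hyperplane $c$ let $M(c)$ be the set of minimal hyperplanes below it. Suppose that two remaining hyperplanes $c,c'$ cross. Then an element of $M(c)$ lies in a common $P_x$ with $c'$ and does not cross $c'$, so it lies in $M(c')$. Thus $M(c)=M(c')$. For each value $M$ we move the base vertex to the vertex with ideal $M$. This lowers the level of all $c$ with $M(c)=M$, and the same $g(n,l-1)$ colours can be used for all $M$. The claim follows, and it gives $1+g(n,l)\le(1+\Delta l)^n$.

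Colour a vertex $z$ with $d(o,z)\le l$ by the set of pairs (colour, level) of the maximal elements of $P_z$. Distinct elements of $P_x$ of the same level cross. Hence two vertices $z,z'\le x$ with the same colour are equal. The number of colours is polynomial in $l$.

It remains to localize. Cut $\Z$ into intervals of length $4LR$, in two ways which differ by a shift of $2LR$. For each way, call two words equivalent if their lengths lie in one interval, with left end $s$ say, and their first $\max(0,s-LR)$ letters agree. The classes have diameter at most $10LR$. Words at distance at most $LR$ are equivalent for one of the two ways. By means of the $\sigma_j$ we get $2^m$ partitions of $X$ such that any two vertices at distance at most $R$ lie in one class of one of them. By (\ref{lower}) the classes have diameter at most $R'=10mLR$.

Choose a point $x_U$ in each class $U$. By (\ref{flow}) the vertex $\phi^{R'}(x_U)$ lies below all points of $U$, at distance at most $(n+1)R'$. Use it as base vertex and colour $U$ as above. The colour of a vertex is the list of its $2^m$ colours.
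\end{proof}

\begin{proof} (of Proposition \ref{labels})

Fix $z$, and let $r\ge2$ be a power of $2$. An {\it $r$-window} is a chain $c_1<\cdots<c_r$ such that $P_z\cup\dn c_r=P_w$ for a vertex $w$, and
$$|P_w\setminus(P_z\cup\dn c_1)|\le r^6,\qquad c_1\notin P_\pi,\quad\mbox{where }\pi=\phi^{Kr}(w).$$
We call $\pi$ the {\it anchor} of the window. Put $E=(2\Delta+2)^{nK}$. The window is a subset of $P_w\setminus P_\pi$, and $d(w,\pi)\le nKr$. So at most $E^r$ windows have a given anchor. If a window contains $c$, its anchor lies within $r^6+nKr$ of the vertex with ideal $P_z\cup\dn c$. This leaves at most $E^{r^6+r}$ anchors.

Label the hyperplanes independently and uniformly with $q=36E^4$ labels. A bad event of scale $r$ is the event that $r^6$ given pairwise disjoint $r$-windows with a common anchor all carry the same word of labels. It involves $r^7$ hyperplanes. Its probability is $q^{-r(r^6-1)}\le(6E^2)^{-r^7}$. A hyperplane is involved in at most $E^{2r^7}$ bad events of scale $r$.

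The local lemma \cite[Lemma 5.1.1]{AS} says that finitely many such events $e$ can be avoided simultaneously if there are weights $x_e\in(0,1)$ with $\Pr(e)\le x_e\prod(1-x_{e'})$. Here $e'$ runs over the other events which share a hyperplane with $e$. Give the events of scale $r$ the weight $(4E^2)^{-r^7}$. The events involving a fixed hyperplane have total weight at most $\sum_r4^{-r^7}<1/3$. So the product is at least $(2/3)^{r^7}$, and the condition holds. By compactness there is a labelling for which no bad event occurs. We fix it.

For each $r$, each anchor and each word of labels, choose a maximal disjoint family of $r$-windows with this anchor and this word. Its union has fewer than $r^7$ elements, which we number. Every window with this anchor and this word meets the union. Let the {\it number} of the window be the least number which it contains.

Consider an increasing word $a_1a_2\ldots$, a power $r=2^p\ge r_0$ and a positive multiple $s$ of $r$. We form a message which says whether $a_{s-r+1},\ldots,a_s$ is an $r$-window. If so, the message also gives its number, and the colour of its anchor from Lemma \ref{poly} with $R=r^7$. This takes $O(\log r)$ bits. We write these bits at the positions $i\in(s,s+r)$ which are odd multiples of $2^{\lfloor p/2\rfloor}$. There are at least $\sqrt r/2$ such positions, which is enough if $r_0$ is large. A position is used by at most two values of $p$. Let $\xi_z(a_1\ldots a_i)$ consist of the label of $a_i$ and the two bits at position $i$, unused bits being $0$.

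Now take data as in the proposition, and suppose that the values of $\xi_z$ agree for $s-r<i\le s+r$. Let $P_w=Z_s$. By (\ref{flow}) we have $\pi=\phi^{Kr}(w)\le y$, so $a_{s-r+1},\ldots,a_s$ is an $r$-window. The two messages agree. Hence $a'_{s-r+1},\ldots,a'_s$ is an $r$-window with the same labels and the same number, and its anchor $\pi'$ has the colour of $\pi$. We have $\pi'\le y$ and $d(\pi,\pi')\le r^6+2nKr\le r^7$, so $\pi=\pi'$. Thus the two windows have an element in common. But the second lies in $P_y$ and the first is disjoint from $P_y$.
\end{proof}

\subsection{Tents}

For $z=o$ the two estimates required in Proposition \ref{labels} can fail. We will therefore also write down pieces of a word with labels $\xi_z$ for other vertices $z$. When the word grows, such a piece is first written and then erased again. We begin with the rule which selects the pieces.

Let $J\subset\{1,\ldots,m\}$ be nonempty. A {\it box} of rank $k\ge0$ is a set $B=\theta+[0,32^k)^J$ with $\theta\in32^k\Z^J$. Its {\it parity} is $\theta/32^k$ modulo $2$. Let $B^+$ be the closed neighbourhood of $B$ of radius $32^k/4$ in the maximum norm. Distinct boxes of the same rank and parity have disjoint neighbourhoods.

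Let $0=\gamma(0),\gamma(1),\ldots$ be a finite sequence in $\Z^J$ which is nondecreasing in every coordinate. Put $\mu_s(t)=\min_j(t_j-\gamma_j(s))$. We call $B$ {\it old at $s$} if $\mu_s(\theta)\ge3\cdot32^k$. Then $B$ and all boxes inside it are old at every $s'\le s$. For $t\in B^+$ we have
\begin{equation}\label{old}
\mu_s(t)>2\cdot32^k\ \mbox{ if $B$ is old at $s$},\qquad\mu_s(t)<5\cdot32^k\ \mbox{ if it is not.}
\end{equation}
Let $\kappa_t(s)=2^l$, where $l$ is the largest rank of a box which contains $t$ and is old at $s$. If there is no such box, let $\kappa_t(s)=0$. Define a counter by $\rho_t(0)=0$ and
$$\rho_t(s)=\begin{cases}\rho_t(s-1)+1&\mbox{if this is at most }\kappa_t(s),\\0&\mbox{otherwise.}\end{cases}$$
The function $\kappa_t$ is nonincreasing. So the zeros of $\rho_t$ in $[0,s]$ are more than $\kappa_t(s)$ apart. If $B$ is old at $s$, then the restrictions of $\kappa_t$ and $\rho_t$ to $[0,s]$ are the same for all $t\in B$.

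\begin{Def}
A tent is a pair $(s,B)$, where $B$ is a box of rank $k\ge k_0$ which is old at $s$, and $\rho_t(s)=2^k$ for $t\in B$. The tent is running at $s'\ge s$ if $B$ is old at $s'$ and $s'-s<2H2^k$.
\end{Def}

\begin{Lem}\label{tentcolour}
The tents can be coloured with a finite set of colours, depending only on $n$, such that the following holds. The colour of $(s,B)$ depends only on $B$ and $\gamma(0),\ldots,\gamma(s)$, and it determines the parity of $B$. If distinct tents $(s,B)$ and $(s',B')$ have the same colour, $s\le s'$ and $B^+\cap B'^+\ne\emptyset$, then $(s,B)$ is not running at $s'$.
\end{Lem}

\begin{proof}
Consider the pairs $(s,M)$, where $M$ is a maximal box which is old at $s$. A tent $(s,B)$ belongs to the pair with $B\subset M$. We say that $(s,M)$ obstructs a different pair $(s',M')$ if tents $(s,B)$ and $(s',B')$ belong to them such that $(s,B)$ is running at $s'$ and $B^+\cap B'^+\ne\emptyset$.

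We bound the number of pairs which obstruct $(s',M')$. The box $B$ lies in a maximal box $M''$ which is old at $s'$, and $M''^+$ meets $M'^+$. Apply (\ref{old}) to $M'$, $M''$ and the next larger boxes. It shows that the ranks of $M'$ and $M''$ differ by at most one. So there are boundedly many $M''$.

Fix $M''$ and $t\in M''$. Since $M''\subset M$, it remains to count the values of $s$. We have $\rho_t(s)=2^k\le\kappa_t(s')$, where $k$ is the rank of $B$. Thus $s_0=s-2^k$ is a zero of $\rho_t$ with
$$2^k\le s'-s_0<(2H+1)2^k\le(2H+1)\kappa_t(s').$$
This leaves at most $2H+2$ values of $s_0$, and for each of them at most $1+\log_2(2H+1)$ values of $k$.

Now colour the pairs greedily, by increasing $s$ and for equal $s$ in a fixed order of all boxes. Each pair avoids the colours already given to pairs which obstruct it. For equal $s$ obstruction is symmetric, so a pair never has the colour of a pair which it obstructs. The colour of a tent consists of the colour of its pair and the parity of its box. Tents belonging to one pair have the same rank. So for two of them with the same parity the neighbourhoods are disjoint.
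\end{proof}

We also need cut-off functions which are locally constant on smaller boxes of the same parity. Compare the nested coverings in \cite{BS} and \cite{LS}.

\begin{Lem}\label{cutoff}
For every box $B$ of rank $k\ge k_0$ there is a $1$-Lipschitz function $\chi_B:\Z^J\to\Z_{\ge0}$ which is at least $H2^k$ on $B$ and vanishes outside the interior of $B^+$. Moreover $\chi_B(t)=\chi_B(t')$ if $t,t'$ are adjacent and lie in $B'^+$, where $B'$ has the parity of $B$ and a rank $k'$ with $1\le k'<k$.
\end{Lem}

\begin{proof}
It suffices to treat $|J|=1$ and to take the minimum over the coordinates. Call a unit edge free if it lies in none of these $B'^+$. Call a box opposite if its parity differs from that of $B$. Each component of $B^+\setminus B$ contains $4$ opposite boxes of rank $k-1$. The middle half of an opposite box of rank $k'\ge1$ has no edge in common with any $B'^+$ of rank $k'$, and it contains $8$ opposite boxes of rank $k'-1$. Hence each component has at least $4\cdot8^{k-1}\ge H2^k$ free edges. For $t\in B^+$ count the free edges of $B^+$ on either side of $t$, and let $\chi_B(t)$ be the smaller number.
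\end{proof}

A {\it configuration} is a tuple $(v,(u_j)_{j\in J})$ of increasing words whose letters all lie in one set $P_x$. Write $v=a_1a_2\ldots$ and $t=(|u_j|)_{j\in J}$. For $1\le s\le|v|$ let $\gamma_j(s)$ be the number of letters of $u_j$ in $\dn a_s$. These letters form a prefix of $u_j$. We use the tents of this sequence $\gamma$.

Let $(s,B)$ be a tent of rank $k$ with $t\in B^+$. Let $z_B$ be the vertex whose ideal is generated by the first $\theta_j-32^k$ letters of the words $u_j$. Let $e\le|v|$ be the last position at which $B$ is old. The {\it block} of the tent is a word of length
\begin{equation}\label{length}
\max\bigl(0,\ \min(e-s,\ 2H2^k-(e-s),\ \chi_B(t))\bigr).
\end{equation}
Its $i$-th letter consists of the label $\xi_{z_B}(a_1\ldots a_{s+i})$, a mark if $i=1$, and the $i$-th bit of a header. The header consists of $k$ ones, a zero, the $2k$ binary digits of $s$ modulo $4^k$, and then zeros.

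For a colour $\beta$ let $F_\beta$ be the concatenation of the blocks of all tents $(s,B)$ of colour $\beta$ with $t\in B^+$, in the order of $s$. The values of $s$ are distinct by Lemma \ref{tentcolour}. The word $F_\beta$ is written in a fixed finite alphabet.

\begin{Lem}\label{lip}
If two configurations differ by one letter at the end of one word, then their words $F_\beta$ have distance at most one.
\end{Lem}

\begin{proof}
First append a letter to $v$. New tents have empty blocks. The block of an earlier tent changes only if the tent is running at $|v|$, and then by at most one letter at its end. By Lemma \ref{tentcolour} such a tent is the last one in the concatenation for $v$.

Now append a letter to $u_j$, so that $t$ moves to an adjacent point $t'$. Only boxes with $t,t'\in B^+$ can give a nonempty block for either configuration, and we consider only these. If such a box is old at $s$ for one configuration, then $\gamma_j(s)<t_j$. Hence $\gamma(0),\ldots,\gamma(s)$ are the same for both. So the tents, their colours, the positions $e$ and the vertices $z_B$ do not change. Only the term $\chi_B(t)$ in (\ref{length}) can change, by at most one.

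Suppose that the block of $(s,B)$ changes. Then $\chi_B(t)\ne\chi_B(t')$ and $e-s<2H2^k$. We claim that this tent is the last one. Let $(s',B')$ be a later one. By Lemma \ref{tentcolour} the first tent is not running at $s'$. So $s'>e$, i.e.\ $B$ is not old at $s'$. Since $B'$ is old at $s'$, we have $B'\ne B$, and (\ref{old}) shows that $B'$ has rank at most $k$. The boxes have the same parity and their neighbourhoods meet, so the rank of $B'$ is less than $k$. Now Lemma \ref{cutoff} gives $\chi_B(t)=\chi_B(t')$, a contradiction.
\end{proof}

\subsection{The Embedding}

For $1\le i\le m$, a nonempty set $J\subset\{1,\ldots,m\}$ and a colour $\beta$, let $F_{i,J,\beta}(x)$ be the word $F_\beta$ of the configuration $(\sigma_i(x),(\sigma_j(x))_{j\in J})$. We can pass from the configuration of $x$ to that of $y$ through the common prefixes. So $F_{i,J,\beta}$ is $(m+1)L$-Lipschitz by Lemma \ref{lip}. Let $G_i(x)$ be the word formed by the values of $\xi_o$ on the successive nonempty prefixes of $\sigma_i(x)$. The map $G_i$ is $L$-Lipschitz.

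Given $i$ and two vertices $x,y$, we write $\sigma_i(x)=a_1a_2\ldots$ and $\sigma_i(y)=a'_1a'_2\ldots$. Let $\alpha_j(s)$ be the number of letters of $\sigma_j(x)$ outside $\dn a_s$. Let $\alpha'_j(s)$ be the number of letters of $\sigma_j(y)$ outside $\dn a'_s$. For $s=0$ all letters are counted. These functions are nonincreasing, and $\alpha_j(s)=t_j-\gamma_j(s)$ in the configuration of $x$.

The lower bound rests on the next lemma. It says that a tent of $x$ is also a tent of $y$, unless the words $F_{i,J,\beta}$ already separate the two vertices.

\begin{Lem}\label{compare}
Let $r=2^p$ with $p\ge k_0$, and let $d(x,y)\le Kr$. Suppose that $d(F_{i,J,\beta}(x),F_{i,J,\beta}(y))<r$ for all $\beta$. Let $s_1$ satisfy
$$|\sigma_i(x)\wedge\sigma_i(y)|\le s_1\le|\sigma_i(x)|-12r,\qquad\alpha_j(s_1+12r)\ge5(8r)^5\ \mbox{ for }j\in J.$$
Then there are a vertex $z\le x,y$ and an integer $b\ge s_1$, with $b+3r\le s_1+12r$ and $b+3r\le|\sigma_i(y)|$, such that:
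\begin{description}
\item[(a)] $\alpha'_j(b+3r)>2r^5$ for $j\in J$.
\item[(b)] For $j\in J$, the letters of $\sigma_j(x)$ in $\dn a_{b+3r}$ and the letters of $\sigma_j(y)$ in $\dn a'_{b+3r}$ lie in $P_z$.
\item[(c)] $\xi_z(a_1\ldots a_s)=\xi_z(a'_1\ldots a'_s)$ for $b<s\le b+3r$.
\end{description}
\end{Lem}

\begin{proof}
We first find a tent for $x$. Let $t$ be the vector of lengths in the configuration of $x$. Since $32^{p+3}=(8r)^5$, (\ref{old}) gives $\kappa_t(s_1+12r)\ge8r$. So the zeros of $\rho_t$ in $[0,s_1+12r]$ are more than $8r$ apart. Hence there is $b_0\in[s_1,s_1+6r]$ such that $\rho_t$ has no zero in $(b_0,b_0+6r]$.

Put $b=b_0+2r$. Then $\rho_t(b)\ge2r$, so there is $k\ge p$ with $2^{k+1}\le\rho_t(b)<2^{k+2}$. Put $s=b-\rho_t(b)+2^k$. We have
$$\rho_t(s)=2^k,\qquad2^k\le b-s<3\cdot2^k .$$
Let $B$ be the box of rank $k$ containing $t$. It is old at $b+4r$, because $\kappa_t(b+4r)\ge\rho_t(b+4r)\ge2^k$. Thus $(s,B)$ is a tent with $e\ge b+4r$. Let $\beta$ be its colour.

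Put $l=|\sigma_i(x)\wedge\sigma_i(y)|$. Then $l\le b$, and both words have length at most $l+LKr$. It follows that
$$e-s\le H2^k,\qquad|s-l|\le H2^k .$$
So the block of $(s,B)$ has length $e-s\ge b+4r-s$. Its first $b+3r-s$ letters lie in the common prefix of $F_{i,J,\beta}(x)$ and $F_{i,J,\beta}(y)$. Only the first of them is marked. Hence they also begin the block of a tent $(s',B')$ of colour $\beta$ for $y$. Since $b+3r-s\ge2^k\ge3k+1$, the headers show that $B'$ has rank $k$ and that $s'\equiv s$ modulo $4^k$.

We have $d(\sigma_j(x),\sigma_j(y))\le H2^k<32^k/4$. So the vector of lengths for $y$ lies in $B^+$ as well as in $B'^+$. The parities agree, hence $B'=B$. Moreover, for $j\in J$ the words $\sigma_j(x)$ and $\sigma_j(y)$ share their first $\theta_j-32^k$ letters. Thus $z=z_B$ is the same vertex for $x$ and for $y$.

Next we show $s'=s$. If $s'>l$, then $s'-l\le LKr\le H2^k$. Suppose $s'\le l$. The box $B$ is old at $l$ for $x$, so $\gamma_j(l)<\theta_j-32^k$ for $j\in J$. As $a_l=a'_l$, the vector $\gamma(l)$ is the same for $y$, and $B$ is old at $l$ for $y$. The block of $(s',B)$ is not empty, so (\ref{length}) gives $l-s'<2H2^k$. In both cases $|s-s'|<3H2^k<4^k$, and therefore $s'=s$.

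Now (c) follows by comparing the two blocks. The block for $y$ has length at least $b+3r-s$, so $B$ is old at $b+3r$ for both vertices. This gives (b) by the definition of $z_B$, and (a) by (\ref{old}).
\end{proof}

\begin{proof} (of Theorem \ref{main})

The maps $G_i$ and $F_{i,J,\beta}$ are Lipschitz, and their number is bounded in terms of $n$. We show that, if $d(x,y)$ is large, one of them sends $x,y$ to words at distance at least $d(x,y)/K$.

Let $r$ be the largest power of $2$ with $205(m+1)r\le d(x,y)/2m$. Then $d(x,y)\le Kr$. Assume that all our maps send $x,y$ to words at distance less than $r$. We may suppose $|P_x\setminus P_y|\ge d(x,y)/2$. Then some $\sigma_i(x)$ has at least $205(m+1)r$ letters outside $P_y$, and these form a suffix. Put $s_0=|\sigma_i(x)|-205(m+1)r$. We have $a_s\notin P_y$ for $s>s_0$, and hence $|\sigma_i(x)\wedge\sigma_i(y)|\le s_0$. The words $G_i(x)$ and $G_i(y)$ agree up to position $|\sigma_i(x)|-r$. In particular $\sigma_i(y)$ has at least this length.

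The sets $J(s)=\{j\mid\alpha_j(s)\ge5(8r)^5\}$ decrease with $s$. Consider them at $s=s_0+204\,lr$ for $l=0,\ldots,m+1$. Two consecutive sets agree, say
$$J=J(s_1)=J(s_1+204r).$$
Put $s_2=s_1+192r$. We claim that
\begin{equation}\label{young}
\alpha_j(s_2),\ \alpha'_j(s_2)<5(128r)^5\qquad\mbox{for }j\notin J .
\end{equation}
This is clear for $\alpha_j$. If it fails for $\alpha'_j$, apply Lemma \ref{compare} with $x$ and $y$ interchanged, with the set $\{j\}$ and with $16r$ in place of $r$. Part (a) gives $\alpha_j(s_1)>2(16r)^5>5(8r)^5$, contrary to $j\notin J(s_1)$.

If $J\ne\emptyset$, apply Lemma \ref{compare} with $s_2$ in place of $s_1$ to get $z$ and $b\ge s_2$. If $J=\emptyset$, put $z=o$ and $b=s_2$. Then (b) is void, and (c) holds by the agreement of $G_i(x)$ and $G_i(y)$. In both cases choose a multiple $s$ of $r$ with $b+r\le s\le b+2r$. We check the hypotheses of Proposition \ref{labels}.

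We have $a_{s-r+1}\notin P_y$. By (b) and Proposition \ref{cover}, every element of $Z_s\setminus P_z$ is a letter of some $\sigma_j(x)$ with $j\notin J$. If it is not in $Z_{s-r+1}$, it is counted by $\alpha_j(s-r+1)$. If it is not in $Z'_s$, then it is counted by $\alpha'_j(s)$, or it is one of the at most $LKr$ letters of $\sigma_j(x)$ which are missing in $\sigma_j(y)$. The same argument applies to $Z'_s\setminus Z_s$. By (\ref{young}),
$$|Z_s\setminus Z_{s-r+1}|,\ |Z_s\triangle Z'_s|\ \le\ 2m\bigl(5(128r)^5+LKr\bigr)\ \le\ r^6$$
for large $r$. Now Proposition \ref{labels} contradicts (c).

This proves the lower bound for $d(x,y)\ge R$, where $R$ depends only on $n$ and $\Delta$. Colour $X$ with boundedly many colours so that distinct vertices at distance less than $R$ have different colours. Regard the colour as a word of length one, and add it as one more factor. We obtain a bilipschitz embedding into a product of trees of words over finite alphabets. Coding the letters by binary words of equal length embeds each of these trees into $T$ in a bilipschitz way.
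\end{proof}

\begin{proof} (of Corollary \ref{groups})

The complex has bounded degree, since the action is proper and cocompact, and the group is quasiisometric to it. The tree $T$ embeds isometrically into the free group of rank two. This group embeds quasiisometrically into $\Hy^2$ as an orbit of a Schottky group. Compose these maps with the embedding of Theorem \ref{main}.
\end{proof}

\begin{proof} (of Corollary \ref{tww})

A finite product of trees of bounded valence has finite twin-width \cite{BGTT} and separation profile $O(r/\log r)$ \cite{BST}. By the same papers, both properties pass to every graph of bounded degree which embeds quasiisometrically into such a product.
\end{proof}

\begin{thebibliography}{AGHR}

\bibitem[AGHR]{AGHR} N. Alon, J. Grytczuk, M. Ha{\l}uszczak, O. Riordan, {\it Nonrepetitive colorings of graphs}, Random Structures Algorithms 21 (2002).

\bibitem[AS]{AS} N. Alon, J. Spencer, {\it The probabilistic method}, Wiley.

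\bibitem[BST]{BST} I. Benjamini, O. Schramm, \'A. Tim\'ar, {\it On the separation profile of infinite graphs}, Groups Geom. Dyn. 6 (2012).

\bibitem[BGTT]{BGTT} \'E. Bonnet, C. Geniet, R. Tessera, S. Thomass\'e, {\it Twin-width VII: groups}, arXiv:2204.12330.

\bibitem[BF]{BF} T. Britz, S. Fomin, {\it Finite posets and Ferrers shapes}, Adv. Math. 158 (2001).

\bibitem[BDS]{BDS} S. Buyalo, A. Dranishnikov, V. Schroeder, {\it Embedding of hyperbolic groups into products of binary trees}, Invent. Math. 169 (2007).

\bibitem[BS]{BS} S. Buyalo, V. Schroeder, {\it Embedding of hyperbolic spaces in the product of trees}, arXiv:math/0311524.

\bibitem[CH]{CH} V. Chepoi, M. Hagen, {\it On embeddings of CAT(0) cube complexes into products of trees via colouring hyperplanes}, J. Combin. Theory Ser. B 103 (2013).

\bibitem[DP]{DP} J. Davies, H. Petyt, {\it CAT(0) square complexes that do not embed into finite products of trees}, arXiv:2609.17285.

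\bibitem[DS]{DS} A. Dranishnikov, V. Schroeder, {\it Embedding of Coxeter groups in a product of trees}, arXiv preprint, 2004.

\bibitem[F]{F} S. Felsner, {\it On-line chain partitions of orders}, Theoret. Comput. Sci. 175 (1997), 283--292.

\bibitem[K]{K} D. Kasprowski, {\it Coarse embeddings into products of trees}, arXiv:1810.13361.

\bibitem[LS]{LS} U. Lang, T. Schlichenmaier, {\it Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).

\bibitem[LC]{LC} C. Le Coz, {\it Poincar\'e profiles of lamplighter diagonal products}, arXiv:2007.04709.

\bibitem[N]{N} P. Nairne, {\it Embedding relatively hyperbolic groups into products of binary trees}, arXiv:2412.16029.

\bibitem[Ro]{Ro} M. Roller, {\it Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.

\bibitem[R]{R} A. Rull, {\it Embedding of right-angled Artin and Coxeter groups into products of trees}, thesis, Universit\"at Z\"urich.

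\bibitem[S]{S} M. Sageev, {\it Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem[W]{W} N. Wright, {\it Finite asymptotic dimension for CAT(0) cube complexes}, Geom. Topol. 16 (2012).

\end{thebibliography}

\end{document}
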